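\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{a4wide}
\usepackage[colorlinks=true]{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}
\newtheorem{prop}{Proposition}[section]
\newtheorem{lemm}[prop]{Lemma}
\theoremstyle{definition}
\newtheorem{defi}[prop]{Definition}
\theoremstyle{remark}
\newtheorem{rem}{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\Sph}{\mathbb{S}}
\newcommand{\Hyp}{\mathbb{H}}
\newcommand{\eps}{\varepsilon}
\newcommand{\mc}{\mathcal}
\DeclareMathOperator{\Mob}{M\ddot{o}b}

\title[Differentiable rigidity of boundary actions]{Differentiable rigidity of bunched boundary actions in higher dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Let a hyperbolic group act smoothly on a closed manifold of dimension $n\geq 2$, in a way topologically conjugate to its action on its boundary. We prove that if the action is expanding, with rates pinched within a factor smaller than $2n/(2n-1)$, then it is smoothly conjugate to the M\"obius action of a cocompact lattice. This extends Ghys's differentiable rigidity of Fuchsian groups to all dimensions, under an open condition on first derivatives. No invariant structure and no closeness to a model are assumed. The proof combines a Taylor expansion with dimension theory. It follows that a bi-H\"older conjugacy between a cocompact M\"obius lattice and a smooth action is smooth once the product of its two exponents exceeds $1-\frac1{2n}$, and that quasi-Fuchsian Anosov flows have no bunched analogue in higher dimension.
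\end{abstract}

\maketitle

\section{Introduction}

Consider a closed connected smooth manifold $S$ of dimension $n$, with a fixed Riemannian metric, and a word hyperbolic group $\Gamma$ acting on $S$ by $C^r$ diffeomorphisms. We call this a \emph{boundary action} if it is topologically conjugate to the action of $\Gamma$ on its Gromov boundary. Write $m(E)=\|E^{-1}\|^{-1}$ for the conorm of a linear map. We say that the action is \emph{bunched} if
\begin{equation}\label{bunched}
\forall x\in S,\ \exists \gamma\in\Gamma,\quad \|d\gamma(x)\|\,|\det d\gamma(x)|^2<m(d\gamma(x))^{2n+2}.
\end{equation}
This inequality forces $m(d\gamma(x))>1$, and it follows from the simpler one
\[\|d\gamma(x)\|<m(d\gamma(x))^{\frac{2n}{2n-1}}.\]
The basic example is a cocompact lattice of $\Mob(\Sph^n)={\rm Isom}(\Hyp^{n+1})$ acting on the round sphere. When $n=1$, condition \eqref{bunched} only says that every point is expanded by some element.

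Ghys \cite{Ghys93} proved that a $C^r$ boundary action of a surface group on the circle, with $r\geq 3$, is $C^r$ conjugate to a Fuchsian action. The problem we address is whether smoothness also forces a boundary action to be homogeneous when $n\geq 2$. For lattices of higher rank, the smooth rigidity of actions on flag manifolds has been studied in depth by Kanai \cite{Kanai96}, Katok--Spatzier \cite{KS} and Brown--Rodriguez Hertz--Wang \cite{BRHW}. In rank one, Sullivan \cite{Sullivan85} and Bowden--Mann \cite{BM} proved topological stability theorems, and smooth perturbations were investigated by Yue \cite{Yue} and Kanai \cite{Kanai99}; see also Asaoka \cite{Asaoka} for the related action of the parabolic subgroup.

The global results known to us for $n\geq 2$ start from some preserved geometry. Sullivan \cite{Sullivan81} and Tukia \cite{Tukia} assume that the group is uniformly quasiconformal, and Sadovskaya \cite{Sad} makes the same assumption for Anosov systems. It implies that at each fixed point all multipliers have the same modulus. Kanai \cite{Kanai88} and Benoist--Foulon--Labourie \cite{BFL} treat geodesic and contact flows with smooth stable and unstable bundles. For a boundary action this means that there is an invariant symplectic form on the space of pairs of distinct points, so that the multipliers of an element at its two fixed points are reciprocal. In both cases infinitely many identities between multipliers are part of the hypothesis.

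In this work we replace these identities by the open condition \eqref{bunched}. More precisely, we show (see Theorem \ref{Thrigid}) that for $n\geq 2$ and $r\geq n+2$,
\begin{center}
\emph{every bunched $C^r$ boundary action is $C^r$ conjugate\\ to the action of a cocompact lattice of $\Mob(\Sph^n)$.}
\end{center}
The group is not assumed to be a lattice, nor $S$ to be the standard sphere, and the higher derivatives need not be small. Some restriction on the rates is necessary for this conclusion, since complex hyperbolic lattices act analytically with rates in the ratio $2$. We do not settle the problem for actions which are not bunched, and we do not claim that $2n/(2n-1)$ is optimal.

We give two applications. The first (Theorem \ref{Thholder}) is a regularity threshold lying strictly below Lipschitz regularity. If a homeomorphism $h$ conjugates a cocompact lattice of $\Mob(\Sph^n)$ to a group of smooth diffeomorphisms, then
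\[ h\in C^\alpha,\quad h^{-1}\in C^\beta,\quad \alpha\beta>1-\frac1{2n}\quad \Longrightarrow\quad h,h^{-1}\in C^\infty .\]
The second (Theorem \ref{Thflows}) concerns Anosov flows orbit equivalent to a negatively curved geodesic flow. In dimension $3$, Ghys \cite{Ghys92} constructed such flows whose weak foliations are smooth but which are not smoothly orbit equivalent to a hyperbolic geodesic flow. We show that in higher dimension there is no such example with bunched rates. No invariant volume or contact form is assumed.\\

The method takes the idea of a regularity threshold from Guillarmou--de Poyferr\'e \cite{GP}. They paralinearize, in the sense of Bony \cite{Bony}, the non-linear equation satisfied by a H\"older invariant object, and they obtain rigidity above a threshold computed from the expansion rates in an integrated norm. Here the invariant object is a family of affine structures on the punctured manifolds $S\setminus\{\xi\}$, which a priori is not differentiable in $\xi$. We expand the map sending $\xi$ to the straight line of this structure through a given tangent vector. This is done directly on the shadows of the elements of $\Gamma$, which resemble a dyadic decomposition. The linear term has only $n-1$ parameters, and \eqref{bunched} puts the remainder above the threshold for a sum over all shadows to tend to zero. The family of lines therefore has dimension at most $n-1$, while $\xi$ varies in dimension $n$. Since each line passes through its own parameter $\xi$, a topological argument shows that it is straight for the affine structure of each of its points. These are the circles of a M\"obius geometry.

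Several ingredients come from elsewhere. The affine structures are a non-stationary linearization, as in Guysinsky--Katok \cite{GK} and \cite{Sad}. The idea that a jet of these structures is too regular to vary is the one behind the invariant projective structure in Ghys's theorem. The comparison of Hausdorff and topological dimensions is in the spirit of Gromov's obstruction to H\"older embeddings in Carnot spaces \cite{Gromov}. The last step, from uniform quasiconformality to M\"obius maps, is the argument of Sullivan and Tukia.

\section{Affine charts and expansion of the lines}\label{Sec:para}

In Sections \ref{Sec:para} and \ref{Sec:rigid} we fix a bunched $C^r$ boundary action, with $n\geq 2$ and $r\geq n+2$ an integer, and we identify $S$ with $\partial\Gamma$. The objects we construct do not depend on $r$, so the case $r=\infty$ follows.

We fix a word metric, with length $|\gamma|$, and denote by $(\cdot|\cdot)$ the Gromov product on $\Gamma\cup S$ based at the identity $e$. Up to a bounded error, $(\xi|\eta)$ is the distance from $e$ to a geodesic joining $\xi$ to $\eta$. It is bounded on a subset of $(\Gamma\cup S)\times S$ if and only if this subset is relatively compact in the complement of the diagonal. The \emph{shadow} $O_\gamma\subset S$ is the set of endpoints of the geodesic rays from $e$ which pass through $\gamma$. For each $k$, the shadows with $|\gamma|=k$ form a finite cover of $S$ by closed sets. We use the following standard facts (see \cite[Chapter III.H]{BH} for background), in which $D'$ depends only on $D$ and on the word metric.
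\begin{itemize}
\item[(H1)] If $(\xi|\eta)\leq D$ and $\gamma$ lies on a geodesic from $e$ to $\xi$, then $(\gamma|\eta)\leq D'$ and $(\gamma^{-1}\xi|\gamma^{-1}\eta)\leq D'$.
\item[(H2)] If $x\in S$ and $(\gamma|\gamma x)\leq D$, then $\gamma^{-1}$ is within distance $D'$ of every ray from $e$ to $x$. In particular, the number of such $\gamma$ with $|\gamma|=k$ is bounded independently of $x$ and $k$.
\item[(H3)] If $\gamma_j\to\xi\in S$ and $\gamma_j^{-1}\to\xi'\in S$, then the maps $\gamma_j$ converge to the constant $\xi$, locally uniformly on $S\setminus\{\xi'\}$.
\end{itemize}

\subsection{Contraction estimates}
We first make \eqref{bunched} uniform.

\begin{lemm}\label{contraction}
There is $\eps>0$ such that for each $D$ there is $C>0$ with the following property. If $(\gamma|\eta)\leq D$, then $A:=d\gamma^{-1}(\eta)$ satisfies
\begin{gather}
\|A\|^{2n+2}\|A^{-1}\|\leq Ce^{-\eps|\gamma|}|\det A|^2,\label{A1}\\
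\|A\|^{n+2}\|A^{-1}\|\leq Ce^{-\eps|\gamma|}|\det A|,\label{A2}\\
\|A\|\leq \|A\|^2\|A^{-1}\|\leq Ce^{-\eps|\gamma|}.\label{A3}
\end{gather}
\end{lemm}
\begin{proof}
Set
\begin{equation}\label{defq}
q(\gamma,x):=\log\frac{\|d\gamma(x)\|\,|\det d\gamma(x)|^2}{m(d\gamma(x))^{2n+2}}.
\end{equation}
Then $q(\gamma\gamma',x)\leq q(\gamma,\gamma'x)+q(\gamma',x)$, $|q(\gamma,x)|\leq C|\gamma|$ and $q(\gamma,x)\geq-\log m(d\gamma(x))$. By compactness there are a finite set $F\subset\Gamma$ and $c,\delta>0$ such that, for each $x$, some $f\in F$ satisfies $q(f,x)\leq -c$ and has an inverse which is $e^{-c/2}$-Lipschitz on $B(fx,\delta)$.

Starting from $x$ and applying this repeatedly, we obtain $g_0=e$ and $g_j=f_j\cdots f_1$ with $q(g_jg_i^{-1},g_ix)\leq-c(j-i)$ for $i\leq j$. Hence $|g_jg_i^{-1}|$ is comparable to $j-i$, and $(g_j^{-1})$ is a quasi-geodesic ray with uniform constants. Since $g_j^{-1}$ maps $B(g_jx,\delta)$ into $B(x,e^{-cj/2}\delta)$, its endpoint is $x$, by (H3).

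Now take $x=\gamma^{-1}\eta$. By (H2) and the stability of quasi-geodesics, $|\gamma g_j^{-1}|\leq C$ for some $j$. Thus $q(\gamma,x)\leq C-\eps|\gamma|$, which is \eqref{A1} since $d\gamma(x)=A^{-1}$. The bound $|\det A|\leq\|A\|^n$ gives \eqref{A2}. The bound $|\det A|\leq\|A\|^{n-1}\|A^{-1}\|^{-1}$ gives $\|A\|^4\|A^{-1}\|^3\leq Ce^{-\eps|\gamma|}$, and \eqref{A3} follows because $\|A\|\|A^{-1}\|\geq1$.
\end{proof}

\subsection{Affine charts}
For a M\"obius action, the following maps are the stereographic projections.

\begin{prop}\label{charts}
For distinct $\xi,\eta\in S$ there is a $C^r$ diffeomorphism
\[N_{\xi,\eta}:S\setminus\{\xi\}\to T_\eta S,\qquad N_{\xi,\eta}(\eta)=0,\quad dN_{\xi,\eta}(\eta)={\rm Id},\]
with the following properties.\\
1) The maps $N_{\xi,\eta'}\circ N_{\xi,\eta}^{-1}$ are affine.\\
2) For $\gamma\in\Gamma$ one has $N_{\gamma\xi,\gamma\eta}\circ\gamma=d\gamma(\eta)\circ N_{\xi,\eta}$.\\
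3) The derivatives in $x$ of $N_{\xi,\eta}(x)$ of order at most $r$ are jointly continuous in $(\xi,\eta,x)$.
\end{prop}
\begin{proof}
Let $\nabla$ be the Levi-Civita connection and write $\nabla^\gamma:=\gamma_*\nabla=\nabla+B_\gamma$, where $B_\gamma$ is a $C^{r-2}$ section of $S^2T^*S\otimes TS$. We have $B_{\gamma u}-B_\gamma=\gamma_*B_u$. We claim that for $j\leq r-2$, $u\in\Gamma$ and $(\gamma|\eta)\leq D$,
\begin{equation}\label{boundB}
|\nabla^j(\gamma_*B_u)(\eta)|\leq C_{D,u}\,e^{-\eps|\gamma|},\qquad |\nabla^jB_\gamma(\eta)|\leq C_D .
\end{equation}
We argue by induction on $j$, for all $D$ at once. The tensor $(\nabla^\gamma)^i\gamma_*B_u=\gamma_*\nabla^iB_u$ has norm at most $C\|A\|^{2+i}\|A^{-1}\|$ at $\eta$, and this is $\mc{O}(e^{-\eps|\gamma|})$ by \eqref{A3}. Moreover $\nabla^j(\gamma_*B_u)$ is a linear combination of these tensors for $i\leq j$, with coefficients polynomial in the $\nabla^lB_\gamma$, $l<j$. This gives the first bound. The second follows by summing the first along a geodesic from $e$ to $\gamma$, using (H1).

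If $(\gamma|\gamma')\geq k$, the $k$-th vertices of geodesics from $e$ to $\gamma$ and to $\gamma'$ are at bounded distance. So \eqref{boundB} gives $\nabla^j(B_\gamma-B_{\gamma'})(\eta)=\mc{O}(e^{-\eps k})$ when $(\gamma|\eta)$ and $(\gamma'|\eta)$ are bounded. Hence, as $\gamma\to\xi\in S$, the tensors $B_\gamma$ converge in $C^{r-2}_{\rm loc}(S\setminus\{\xi\})$ to a tensor $B_\xi$ which depends continuously on $\xi$. The connections $\nabla^\xi:=\nabla+B_\xi$ satisfy $\gamma_*\nabla^\xi=\nabla^{\gamma\xi}$.

Fix $\eta\neq\xi$, let $\gamma\to\xi$ along a geodesic ray from $e$, and set
\[N_\gamma:=A^{-1}\circ\exp_{\gamma^{-1}\eta}^{-1}\circ\,\gamma^{-1},\qquad A=d\gamma^{-1}(\eta).\]
By (H3), this map is eventually defined and injective on any given compact subset of $S\setminus\{\xi\}$. Normal coordinates are affine for a connection $\nabla+B'$ with $B'$ uniformly bounded. Therefore $\nabla dN_\gamma=dN_\gamma\circ(B_\gamma+\gamma_*B')$, and $\gamma_*B'\to0$ locally uniformly by \eqref{A3}. Along paths this is a linear differential equation for $dN_\gamma$, and $S\setminus\{\xi\}$ is connected. It follows that $N_\gamma$ converges in $C^2_{\rm loc}$ to a local diffeomorphism $N=N_{\xi,\eta}$, which is the unique solution of
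\[\nabla dN=dN\circ B_\xi,\qquad N(\eta)=0,\quad dN(\eta)={\rm Id}.\]
Uniqueness gives 1) and 2). Continuous dependence and differentiation of the equation give 3).

A local diffeomorphism which is a $C^1_{\rm loc}$ limit of injective maps is injective. To prove surjectivity, write $N_{\xi,\eta}=A^{-1}\circ N_{\gamma^{-1}\xi,\gamma^{-1}\eta}\circ\gamma^{-1}$. By (H1) and 3), the image of the middle factor contains a ball of fixed radius centered at $0$. Since $\|A\|\to0$, the map $N_{\xi,\eta}$ is onto.
\end{proof}

The next estimate will control all our sums over shadows.

\begin{lemm}\label{volume}
For each $\eta\in S$ and each $D$ there is $C>0$ such that for all $k$
\[\sum_{|\gamma|=k,\ (\gamma|\eta)\leq D}|\det d\gamma^{-1}(\eta)|\leq C.\]
\end{lemm}
\begin{proof}
There is a ball $U$ around $\eta$ on which $(\gamma|\cdot)$ is bounded, uniformly over all $\gamma$ with $(\gamma|\eta)\leq D$. The density $|\det d\gamma^{-1}|\,{\rm vol}$ is parallel for $\nabla^\gamma$, so \eqref{boundB} bounds $d\log|\det d\gamma^{-1}|$ on $U$. Thus $|\det d\gamma^{-1}(\eta)|\leq C\,{\rm vol}(\gamma^{-1}U)$. By (H2), for fixed $k$ the sets $\gamma^{-1}U$ have uniformly bounded overlap.
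\end{proof}

\subsection{Expansion of the lines}\label{Sec:lines}

\begin{defi}
A \emph{$\xi$-line} is the union of $\{\xi\}$ and the preimage under $N_{\xi,\eta}$ of an affine line. It is a Jordan curve, and the notion does not depend on $\eta$.
\end{defi}

Fix $\eta\in S$ and a unit vector $\zeta\in T_\eta S$. For $\xi\neq\eta$ we write $N_\xi=N_{\xi,\eta}$ and
\[c_\xi(t):=N_\xi^{-1}(t\zeta),\qquad c_\xi(\pm\infty):=\xi,\qquad L_\xi:=c_\xi([-\infty,\infty]).\]
So $L_\xi$ is the $\xi$-line tangent to $\zeta$. The map $(\xi,t)\mapsto c_\xi(t)$ is continuous on $(S\setminus\{\eta\})\times[-\infty,\infty]$. At $t=\pm\infty$ this holds because $N_\xi(x)$ is locally bounded for $x\neq\xi$.

We record the jet of $c_\xi$ modulo the homographies
\[\mu_b(t):=\frac{t}{1+bt},\qquad \mu_b\circ\mu_{b'}=\mu_{b+b'}.\]
Work in normal coordinates at $\eta$. If $c$ is a germ of $C^{n+1}$ curve with $c(0)=\eta$ and $c'(0)=\zeta$, there is a unique $b$ such that $(c\circ\mu_b)''(0)=c''(0)-2b\zeta$ is orthogonal to $\zeta$. Let $J(c)\in(T_\eta S)^n$ be the list of the derivatives of $c\circ\mu_b$ at $0$ of orders $2,\dots,n+1$. It is a polynomial function of the $(n+1)$-jet of $c$. Moreover $J(c)=J(\tilde c)$ if and only if $c$ and $\tilde c\circ\mu_b$ have the same $(n+1)$-jet for some $b$. We define the continuous map
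\begin{equation}\label{defPhi}
\Phi:S\setminus\{\eta\}\to(T_\eta S)^n,\qquad \Phi(\xi):=J(c_\xi).
\end{equation}

\begin{prop}\label{paralin}
Let $K\subset S\setminus\{\eta\}$ be compact and $T>0$. There are $C,k_0>0$ such that the following holds for $|\gamma|\geq k_0$, $A=d\gamma^{-1}(\eta)$ and $\xi,\xi'\in K\cap O_\gamma$.\\
1) There are $b\in\R$ with $|b|\leq C\|A\|$ and a vector $w$ in the $(n-1)$-dimensional ellipsoid
\[W_\gamma:=A^{-1}\{v\ |\ v\perp A\zeta,\ |v|\leq C\|A\|^2\}\]
such that, for $|t|\leq T$,
\begin{equation}\label{expansion}
N_\xi\circ c_{\xi'}\circ\mu_b(t)=t\zeta+t^2w+R(t),\qquad \|R\|_{C^{n+2}}\leq C\|A\|^3\|A^{-1}\|,
\end{equation}
and the $2$-jet of $R$ at $0$ vanishes.\\
2) If $\Phi(\xi)=\Phi(\xi')$, then $w=0$ and $\|R\|_{C^0}\leq C\|A\|^{n+2}\|A^{-1}\|$.
\end{prop}
\begin{proof}
By equivariance,
\[N_\xi\circ N_{\xi'}^{-1}=A^{-1}\circ\tau\circ A,\qquad \tau:=N_{\gamma^{-1}\xi,\gamma^{-1}\eta}\circ N_{\gamma^{-1}\xi',\gamma^{-1}\eta}^{-1}.\]
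By (H1), $(\gamma|\eta)$ is bounded, and $\gamma^{-1}\xi$ and $\gamma^{-1}\xi'$ stay away from $\gamma^{-1}\eta$. So $\|A\|$ is small for $k_0$ large, and $\tau$ is defined and uniformly bounded in $C^{n+2}$ on a ball of fixed radius. Also $\tau(0)=0$ and $d\tau(0)={\rm Id}$.

Put $a=|A\zeta|$ and $u=A\zeta/a$. Write $\tau(su)=su+s^2(b_1u+v)+\mc{O}(s^3)$, where $v\perp u$ and $b_1,v$ are bounded. Then
\[\tau(\mu_{b_1}(s)u)=su+s^2v+R_1(s),\]
where $R_1$ is bounded in $C^{n+2}$ on a fixed interval and has vanishing $2$-jet at $0$. Since $a\mu_{ab_1}(t)=\mu_{b_1}(at)$, we obtain 1) with
\[b=ab_1,\qquad w=a^2A^{-1}v,\qquad R(t)=A^{-1}R_1(at).\]

If $\Phi(\xi)=\Phi(\xi')$, there is $b'$ such that $N_\xi\circ c_{\xi'}\circ\mu_{b'}$ has the same $(n+1)$-jet as $t\mapsto t\zeta$. Comparing second derivatives with \eqref{expansion} gives $w=(b'-b)\zeta$. As $Aw\perp A\zeta$, this forces $w=0$ and $b'=b$. Hence the $(n+1)$-jet of $R_1$ vanishes, so $|R_1(s)|\leq C|s|^{n+2}$, and 2) follows.
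\end{proof}

\section{Circles and rigidity of the boundary action}\label{Sec:rigid}

We keep the point $\eta$, the vector $\zeta$ and the notation of Section \ref{Sec:lines}. We show that the image of $\Phi$ is small and that its level sets follow the lines. Comparing these two facts will prove that the lines are circles.

\subsection{The threshold estimate}

\begin{prop}\label{nullimage}
The image of $\Phi$ has zero $n$-dimensional Hausdorff measure.
\end{prop}
\begin{proof}It suffices to consider $\Phi(K)$ for $K\subset S\setminus\{\eta\}$ compact. Let $|\gamma|=k$ be large, assume that $O_\gamma$ meets $K$, and choose $\xi\in K\cap O_\gamma$. Set $\delta_\gamma:=\|A\|^3\|A^{-1}\|$ and
\[F_\xi(w):=J\big(t\mapsto N_\xi^{-1}(t\zeta+t^2w)\big).\]
This is a polynomial in $w$ whose coefficients are bounded uniformly for $\xi\in K$. The sets $W_\gamma$ are uniformly bounded by \eqref{A3}. Since $J$ is invariant under the $\mu_b$, \eqref{expansion} shows that $\Phi(K\cap O_\gamma)$ lies in the $C\delta_\gamma$-neighborhood of $F_\xi(W_\gamma)$.

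Each semi-axis of $W_\gamma$ is at least a constant times $\|A\|$, hence at least $\delta_\gamma$ for $k$ large, by \eqref{A3}. The product of the semi-axes is at most
\[C\|A\|^{2n-2}\,\|{\textstyle\bigwedge^{n-1}}A^{-1}\|=C\,\frac{\|A\|^{2n-1}}{|\det A|}.\]
So $\Phi(K\cap O_\gamma)$ is covered by at most $C\delta_\gamma^{1-n}\|A\|^{2n-1}/|\det A|$ sets of diameter at most $C\delta_\gamma$. By \eqref{A1}, the sum of the $n$-th powers of their diameters is at most
\[C\,\frac{\|A\|^{2n+2}\|A^{-1}\|}{|\det A|}\leq Ce^{-\eps k}|\det A|.\]
By Lemma \ref{volume}, the sum over $\gamma$ is $\mc{O}(e^{-\eps k})$, and we let $k\to\infty$.
\end{proof}

\subsection{Level sets}
For $t\in[0,\infty]$ we call $\Lambda_\xi(t):=c_\xi([0,t])$ an \emph{initial arc} of $c_\xi$. It depends continuously on $(\xi,t)$ for the Hausdorff distance $d_H$, and it determines its endpoint $c_\xi(t)$. A \emph{continuum} is a non-empty compact connected set. The next lemma is a unique continuation property.

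\begin{lemm}\label{continuation}
Let $I\subset S\setminus\{\eta\}$ be a continuum on which $\Phi$ is constant. Let $\xi\in I$ and $0\leq t<\infty$. If $c_\xi(t)\notin I$, then $\Lambda_\xi(t)$ is an initial arc of $c_{\xi'}$ for every $\xi'\in I$. The same holds for the negative halves of the lines.
\end{lemm}
\begin{proof}
Put $\Lambda=\Lambda_\xi(t)$. Its endpoint is not in $I$, so $\Lambda\neq\Lambda_{\xi'}(\infty)$ for all $\xi'\in I$. By compactness there are $\delta,T>0$ such that
\begin{equation}\label{boundedtime}
\xi'\in I,\quad d_H(\Lambda_{\xi'}(t'),\Lambda)\leq\delta\quad\Longrightarrow\quad t'\leq T.
\end{equation}
Fix $\xi'\in I$ and let $k$ be large. The connected set $I$ is covered by the finitely many closed sets $O_\gamma$, $|\gamma|=k$. Hence there are points $\xi=\xi_0,\xi_1,\dots,\xi_l=\xi'$ of $I$ and \emph{distinct} elements $\gamma_1,\dots,\gamma_l$ of length $k$ with $\xi_{i-1},\xi_i\in O_{\gamma_i}$.

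Set $t_0=t$. If $t_{i-1}\leq T$, we apply part 2) of Proposition \ref{paralin} to $\xi_{i-1},\xi_i$, with $K=I$, and put $t_i=\mu_b(t_{i-1})$. The inverse charts are uniformly Lipschitz on the ball of radius $T+1$, so \eqref{A2} gives
\[d_H\big(\Lambda_{\xi_i}(t_i),\Lambda_{\xi_{i-1}}(t_{i-1})\big)\leq Ce^{-\eps k}|\det d\gamma_i^{-1}(\eta)|.\]
By Lemma \ref{volume} these errors add up to at most $Ce^{-\eps k}$, which is less than $\delta$ for $k$ large. Then \eqref{boundedtime} gives $t_i\leq T$, and the construction continues until $i=l$. Letting $k\to\infty$, we see that $\Lambda$ is a limit of initial arcs of $c_{\xi'}$, hence is one of them. The proof for negative parameters is identical.
\end{proof}

\begin{lemm}\label{levelsets}
Let $I\subset S\setminus\{\eta\}$ be a continuum on which $\Phi$ is constant. Then $L_\xi$ does not depend on $\xi\in I$. In particular $I$ is a point or a compact arc of this curve.
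\end{lemm}
\begin{proof}
The initial arcs common to all $c_\xi$, $\xi\in I$, form a closed and totally ordered family which contains $\{\eta\}$. Let $\Lambda_*$ be the largest one and $\xi_*$ its endpoint.

Fix $\xi\in I$ and write $\Lambda_*=\Lambda_\xi(t_*)$. By Lemma \ref{continuation} and maximality, $c_\xi(t)\in I$ for all $t>t_*$. Hence $I':=c_\xi([t_*,\infty])$ is a continuum contained in $I\cap L_\xi$, and it contains $\xi_*$ and $\xi$.

Now apply Lemma \ref{continuation} to $I'$ and to the point $\xi_*$, for both halves of the line. It shows that every point of $L_{\xi_*}$ lies in $I'$ or in $L_\xi$. Thus $L_{\xi_*}\subset L_\xi$, and equality holds since both are Jordan curves. Finally, each $\xi$ belongs to $L_\xi$, so $I\subset L_{\xi_*}\setminus\{\eta\}$.
\end{proof}

We now use the following classical results, where $\dim$ is the covering dimension.
\begin{itemize}
\item[(T1)] A subset of a Euclidean space with zero $n$-dimensional Hausdorff measure has dimension at most $n-1$. Adding one point to a non-empty separable metric space does not raise its dimension \cite[Chapters III and VII]{HW}.
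\item[(T2)] Let $f:Y\to Z$ be a continuous map of compact metric spaces. The space $Y'$ of connected components of the fibers of $f$ is compact and metrizable \cite[Chapter XIII]{Nadler}. The induced map $Y'\to Z$ has totally disconnected fibers, and so $\dim Y'\leq\dim f(Y)$ \cite[Theorem VI 7]{HW}.
\item[(T3)] A continuous surjection of compact metric spaces with contractible fibers induces an isomorphism in \v Cech cohomology (Vietoris--Begle, \cite[Section 6.9]{Spanier}). The \v Cech cohomology of a compact metric space vanishes in degrees above its dimension.
\item[(T4)] If $U$ is a non-empty open subset of a continuum $I$, each component of $I\setminus U$ meets $\overline U$ \cite[Chapter V]{Nadler}.
\end{itemize}

\begin{prop}\label{noncompact}
No connected component of a level set of $\Phi$ is compact.
\end{prop}
\begin{proof}
Suppose that $\Phi^{-1}(z)$ has a compact component. A compact component of a locally compact metric space has a neighborhood which is compact and open. So there is an open set $U$, relatively compact in $S\setminus\{\eta\}$, which meets $\Phi^{-1}(z)$ and satisfies $z\notin\Phi(\partial U)$. Put
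\[Z:=(T_\eta S)^n\setminus\Phi(\partial U),\qquad V:=U\cap\Phi^{-1}(Z).\]
Then $V$ is open and non-empty, and $\Phi:V\to Z$ is proper. It extends to a continuous map $f:V^+\to Z^+$ of the one-point compactifications, with $f^{-1}(\infty)=\{\infty\}$.

Let $Y'$ be the space of components of the fibers of $f$. Proposition \ref{nullimage}, (T1) and (T2) give $\dim Y'\leq n-1$. By Lemma \ref{levelsets}, the fibers of $V^+\to Y'$ are points or arcs. Then (T3) yields
\[0=\check H^n(Y';\Z/2)=\check H^n(V^+;\Z/2)=H^n_c(V;\Z/2).\]
This is impossible, since $V$ is a non-empty $n$-manifold.
\end{proof}

From now on we let the base point and the direction vary. For $\xi\neq\eta$ we define the \emph{inversion}
\[\iota_{\xi,\eta}:=N_{\eta,\xi}\circ N_{\xi,\eta}^{-1}:T_\eta S\setminus\{0\}\to T_\xi S\setminus\{0\}.\]

\begin{prop}\label{circles}
1) Every $\xi$-line $L$ is an $\eta$-line for each $\eta\in L$.\\
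2) For $t>0$ and $v\neq0$ one has $\iota_{\xi,\eta}(tv)=t^{-1}\iota_{\xi,\eta}(v)$.
\end{prop}
\begin{proof}
Let $\eta\in L\setminus\{\xi\}$ and let $\zeta$ be a unit tangent vector to $L$ at $\eta$, so that $L=L_\xi$. Let $I$ be the component of $\xi$ in its level set of $\Phi$. By Proposition \ref{noncompact}, $I\cup\{\eta\}$ is a continuum. Applying (T4) to small neighborhoods of $\eta$, we find continua $I_j\subset I$ containing $\xi$ and points $\xi_j\in I_j$ with $\xi_j\to\eta$. By Lemma \ref{levelsets}, $I_j\subset L$ and $L$ is a $\xi_j$-line. This also shows that
\begin{equation}\label{ray}
\Phi\text{ is constant on one of the two arcs of $L\setminus\{\eta\}$ going from $\xi$ towards $\eta$.}
\end{equation}
For $x,y\in L\setminus\{\eta\}$ and $j$ large, the vectors $N_{\xi_j,\xi}(x)$ and $N_{\xi_j,\xi}(y)$ are linearly dependent. In the limit, so are $N_{\eta,\xi}(x)$ and $N_{\eta,\xi}(y)$. Thus $L$ is contained in an $\eta$-line, and therefore equal to it. This proves 1).

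Each $\xi\in L$ now determines a $C^r$ coordinate $t_\xi:L\setminus\{\xi\}\to\R$, up to affine maps. Fix $p\in L$ and define $\Phi$ using a unit tangent vector to $L$ at $p$. By 1), statement \eqref{ray} applies to every $\xi\in L\setminus\{p\}$, with $p$ in place of $\eta$. So $\Phi$ takes at most two values on the open arc $L\setminus\{p\}$, and by continuity it is constant there. Since $n+1\geq3$, for all $\xi,\xi'\in L\setminus\{p\}$ the map $t_{\xi'}\circ t_\xi^{-1}$ has the $3$-jet of a homography at $t_\xi(p)$. As $p$ is arbitrary, its Schwarzian derivative vanishes identically.

Apply this to the line $L$ through $\xi$ and $\eta$ with direction $v$ at $\eta$. We get $\iota_{\xi,\eta}(tv)=f(t)\iota_{\xi,\eta}(v)$, where $f$ is a homography of $(0,\infty)$ with $f(0)=\infty$, $f(1)=1$ and $f(\infty)=0$. Hence $f(t)=1/t$.
\end{proof}

\subsection{Rigidity}
The homogeneity of the inversions is only compatible with bounded distortion.

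\begin{lemm}\label{quasiconformal}
There is $C>0$ such that $\|d\gamma(\eta)\|\leq C\,m(d\gamma(\eta))$ for all $\gamma\in\Gamma$ and $\eta\in S$.
\end{lemm}
\begin{proof}
First let $g$ lie on a ray from $e$ to $\eta$. Choose $\xi$ at distance at least ${\rm diam}(S)/2$ from $\eta$. By (H1), the pairs $(\xi,\eta)$ and $(g^{-1}\xi,g^{-1}\eta)$ lie in a fixed compact set of pairs of distinct points. Let $\iota$ and $\iota'$ be their inversions, and put $P=dg^{-1}(\eta)$, $Q=dg^{-1}(\xi)$. Equivariance gives $Q\circ\iota=\iota'\circ P$. By compactness and Proposition \ref{circles}, for unit vectors $v$ we have, with uniform constants,
\begin{equation}\label{reciprocal}
|\iota(v)|\asymp1,\qquad |Pv|\,|Q\iota(v)|\asymp1.
\end{equation}
For the same reasons, $v\mapsto\iota(v)/|\iota(v)|$ is a uniformly bi-Lipschitz map between unit spheres, its inverse being induced by $\iota_{\eta,\xi}$. The set of unit vectors with $|Pv|<c\|P\|$ has measure $\mc{O}(c)$, and so does the set where $|Q\iota(v)|<c\|Q\|$. For a small uniform $c$, some $v$ is in neither set. Then \eqref{reciprocal} gives $\|P\|\|Q\|\leq C$. Using \eqref{reciprocal} again, now for all unit vectors, we get $m(P)\geq C^{-1}\|Q\|^{-1}\geq C^{-2}\|P\|$.

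A uniform bound follows for $g$ within bounded distance of the ray. Given $\gamma$, take $g$ far along a ray from $e$ to $\eta$. Then $\gamma g$ is within a uniform distance of a ray from $e$ to $\gamma\eta$, and
\[d\gamma(\eta)=\big(d(\gamma g)^{-1}(\gamma\eta)\big)^{-1}\circ dg^{-1}(\eta)\]
is a product of two maps of bounded distortion.
\end{proof}

\begin{theo}\label{Thrigid}
Let $S$ be a closed connected manifold of dimension $n\geq2$, and let $r\geq n+2$ be an integer or $r=\infty$. Consider a $C^r$ boundary action of a hyperbolic group $\Gamma$ on $S$ which satisfies \eqref{bunched}.\\
1) There is a $C^r$ diffeomorphism $H:S\to\Sph^n$ such that $H\gamma H^{-1}\in\Mob(\Sph^n)$ for all $\gamma\in\Gamma$.\\
2) The resulting homomorphism $\Gamma\to\Mob(\Sph^n)$ has finite kernel, and its image is a cocompact lattice.
\end{theo}
\begin{proof}
We follow \cite{Sullivan81,Tukia}. The conformal structures on $T_xS$ form a non-positively curved symmetric space. By Lemma \ref{quasiconformal}, the pull-backs of the Riemannian conformal structure by the elements of $\Gamma$ form a uniformly bounded subset of it. Taking circumcenters, we obtain a bounded measurable $\Gamma$-invariant conformal structure $\kappa$ on $S$.

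Let $x$ be a point of approximate continuity of $\kappa$, let $(g_k)$ be a ray from $e$ to $x$, and let $x'\neq x$. By (H1), after passing to a subsequence, $(\xi_k,\eta_k):=(g_k^{-1}x',g_k^{-1}x)$ converges to a pair $(\xi,\eta)$ of distinct points. With $P_k=dg_k^{-1}(x)$, invariance gives
\[(N_{\xi_k,\eta_k})_*\kappa=(P_k)_*(N_{x',x})_*\kappa .\]
We trivialize $TS$ near $\eta$. The linear maps $P_k$ have bounded distortion. Moreover $\|P_k^{-1}\|\to0$ by \eqref{A3}, since $(g_k^{-1}|\eta_k)$ is bounded. Along a further subsequence, the right hand side thus converges locally in measure to a constant structure. The left hand side converges locally in measure to $(N_{\xi,\eta})_*\kappa$, by Proposition \ref{charts}.

Composing $N_{\xi,\eta}$ with a linear map and sending $\xi$ to $\infty$, we obtain a homeomorphism $H:S\to\R^n\cup\{\infty\}=\Sph^n$. It is a $C^r$ diffeomorphism away from $\xi$, and it carries $\kappa$ to the standard structure almost everywhere. Each $H\gamma H^{-1}$ is then a homeomorphism of $\Sph^n$ which is a conformal $C^r$ diffeomorphism away from two points. It is a M\"obius map, by Liouville's theorem if $n\geq 3$ and by removal of singularities if $n=2$. Choosing $\gamma$ with $\gamma\xi\neq\xi$ and writing $H=(H\gamma H^{-1})^{-1}\circ H\circ\gamma$, we see that $H$ is a $C^r$ diffeomorphism near $\xi$ as well. This proves 1).

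A hyperbolic group acts properly and cocompactly on the triples of distinct points of its boundary. The space of such triples in $\Sph^n$ maps properly and equivariantly onto $\Hyp^{n+1}$, which gives 2).
\end{proof}

\begin{rem}
Smoothness cannot be dropped. If the curvature of a closed manifold is pinched sufficiently close to $-1$, its boundary action is $C^1$ \cite{HP} and bunched. By Gromov--Thurston \cite{GT}, for $n\geq3$ there are such manifolds whose fundamental group is not a cocompact lattice of $\Mob(\Sph^n)$. Theorem \ref{Thrigid} shows that these groups have no bunched boundary action of class $C^{n+2}$, for any smooth structure on their boundary.
\end{rem}

\section{Applications to conjugacies and Anosov flows}

\subsection{Regularity of conjugacies}
Bunching can be read from the multipliers. For $\gamma$ of infinite order, let $\ell(\gamma)=\lim|\gamma^k|/k$. Let $e^{-\chi_1(\gamma)}\geq\dots\geq e^{-\chi_n(\gamma)}$ be the moduli of the eigenvalues of $d\gamma$ at its attracting fixed point.

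\begin{lemm}\label{periodic}
Consider a $C^2$ boundary action such that the identification $\partial\Gamma\to S$ is H\"older for a visual metric. Assume that there is $c>0$ such that, for all $\gamma$ of infinite order,
\begin{equation}\label{multipliers}
\chi_n(\gamma)+2\sum_{i=1}^n\chi_i(\gamma)-(2n+2)\chi_1(\gamma)\leq-c\,\ell(\gamma).
\end{equation}
Then the action is bunched.
\end{lemm}
\begin{proof}
Let $\Sigma$ be the set of bi-infinite words $\omega=(s_i)$ in the generators whose subwords of length $k_0$ are all geodesic. This is a subshift of finite type. For $k_0$ large its words are uniform quasi-geodesics \cite[Theorem III.H.1.13]{BH}. The map $x(\omega):=\lim s_0\cdots s_k\in S$ is H\"older, and $ds_0^{-1}(x(\omega))$ defines a H\"older linear cocycle over the shift. The underlying bundle is trivial, since $\Sigma$ is totally disconnected. A word of period $k$ gives an element $\gamma=s_0\cdots s_{k-1}$ with $\ell(\gamma)\geq c'k$, and its Lyapunov exponents are the $\chi_i(\gamma)/k$.

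For a H\"older cocycle over a subshift of finite type, the Lyapunov exponents of any ergodic measure are simultaneously approximated by those of periodic orbits \cite[Theorem 1.4]{Kalinin}. With $q$ as in \eqref{defq}, consider the subadditive sequence of continuous functions
\[q_k(\omega):=q\big((s_0\cdots s_{k-1})^{-1},x(\omega)\big).\]
By \eqref{multipliers}, its growth rate is at most $-cc'$ for every ergodic measure. The growth rate of $\max q_k$ is the supremum of these rates \cite{Schreiber}, so $q_k\to-\infty$ uniformly. Every point of $S$ is an endpoint of a bi-infinite geodesic, hence a translate of some $x(\omega)$. Subadditivity of $q$ then gives \eqref{bunched}.
\end{proof}

\begin{theo}\label{Thholder}
Let $n\geq2$, let $r$ be as in Theorem \ref{Thrigid}, and let $\Gamma\subset\Mob(\Sph^n)$ be a cocompact lattice. Let $h:\Sph^n\to S$ be a homeomorphism onto a smooth manifold such that $h\gamma h^{-1}$ is $C^r$ for all $\gamma\in\Gamma$. If $h$ is $\alpha$-H\"older and $h^{-1}$ is $\beta$-H\"older, with $\alpha\beta>1-\frac1{2n}$, then $h$ is a $C^r$ diffeomorphism.
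\end{theo}
\begin{proof}
Let $\gamma$ have translation length $l>0$ in $\Hyp^{n+1}$; this is comparable to $\ell(\gamma)$. Near the attracting fixed point of $h\gamma h^{-1}$, the $k$-th iterate of any other point is at a distance from it between $ce^{-kl/\beta}$ and $Ce^{-k\alpha l}$. Orbits in an invariant cone around the slowest generalized eigenspaces have exponential rate $\chi_1$. Orbits in the strong stable manifold of the fastest ones have rate $\chi_n$. Hence $\alpha l\leq\chi_1\leq\chi_n\leq l/\beta$, and the left hand side of \eqref{multipliers} is at most
\[(2n-1)\chi_n-2n\chi_1\leq\Big(\frac{2n-1}{\beta}-2n\alpha\Big)\,l .\]
The constant is negative, and the round metric is bi-H\"older equivalent to a visual metric on $\partial\Gamma$. So Lemma \ref{periodic} and Theorem \ref{Thrigid} apply. The homeomorphism $H\circ h$ of $\Sph^n$ conjugates two cocompact lattices. By Mostow's theorem \cite{Mostow} it is a M\"obius map, and so $h$ is a $C^r$ diffeomorphism.
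\end{proof}

\begin{rem}
Theorem \ref{Thholder} fails for $n=1$, as one sees from nearby points of Teichm\"uller space. Note also that \eqref{bunched} can be checked on finitely many elements, so it is open in the $C^1$ topology. By \cite{Sullivan85}, an action which is $C^1$ close to that of a cocompact M\"obius lattice is topologically conjugate to it. Theorem \ref{Thrigid} thus applies to all $C^r$ actions in a $C^1$ neighborhood of the standard one, however large their higher derivatives are.
\end{rem}

\subsection{Anosov flows with smooth weak foliations}
Let $\varphi_t$ be a smooth Anosov flow on a closed manifold $\mc{M}$, with unstable bundle $E_u$ of rank $n$. We say that it is \emph{$u$-bunched} if for some $t>0$ and all $v\in\mc{M}$
\begin{equation}\label{flowbunched}
\|E\|\,|\det E|^2<m(E)^{2n+2},\qquad E=d\varphi_t|_{E_u(v)}.
\end{equation}
This holds for every flow whose generator is $C^1$ close to that of the geodesic flow of a closed hyperbolic $(n+1)$-manifold. Orbit equivalences below preserve the direction of time.

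\begin{theo}\label{Thflows}
Let $\varphi_t$ be a smooth Anosov flow, topologically orbit equivalent to the geodesic flow of a closed connected negatively curved manifold $M$ of dimension $n+1\geq3$. Assume that $\varphi_t$ is $u$-bunched and that its weak stable foliation is smooth.\\
1) The group $\pi_1(M)$ is isomorphic to a cocompact lattice of $\Mob(\Sph^n)$, and the weak stable foliation has a smooth transverse M\"obius structure.\\
2) If $\varphi_{-t}$ is also $u$-bunched and the weak unstable foliation of $\varphi_t$ is also smooth, then $\varphi_t$ is smoothly orbit equivalent to the geodesic flow of a closed hyperbolic manifold.
\end{theo}
\begin{proof}
Let $\Gamma=\pi_1(M)$, which is torsion free, and let $\widetilde{\mc{M}}$ be the $\Gamma$-cover of $\mc{M}$ corresponding to the unit tangent bundle of $\widetilde M$. Orbit equivalences preserve weak stable leaves, so the leaf space $S$ of the lifted foliation is equivariantly homeomorphic to $\partial\Gamma$. As the foliation is smooth, $S$ is a smooth manifold on which $\Gamma$ acts smoothly. The projection $\pi_+:\widetilde{\mc{M}}\to S$ is a submersion, and $d\pi_+$ is an isomorphism on $E_u$.

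Let $K\subset\widetilde{\mc{M}}$ be a compact set whose translates cover. Given $v\in\widetilde{\mc{M}}$ and $t$ as in \eqref{flowbunched}, choose $\gamma_k$ with $\gamma_k\varphi_{kt}(v)\in K$. Then $d\gamma_k(\pi_+(v))$ agrees with $d\varphi_{kt}|_{E_u(v)}$, up to composition with isomorphisms which are bounded together with their inverses. So $q(\gamma_k,\pi_+(v))\to-\infty$, the action is bunched, and Theorem \ref{Thrigid} gives 1).

Under the assumptions of 2) we get two smooth submersions $\pi_\pm:\widetilde{\mc{M}}\to\Sph^n$. By Mostow's theorem we can arrange that they come from the same identification of $\partial\Gamma$ with $\Sph^n$, hence from the same lattice. The two weak foliations are transverse. So $(\pi_-,\pi_+)$ is an equivariant submersion onto the space of oriented geodesics of $\Hyp^{n+1}$, and its fibers are the orbits of $\varphi_t$.

The unit tangent bundle $T^1\Hyp^{n+1}$ is a principal $\R$-bundle over this space, for the geodesic flow $\psi_t$. Using a partition of unity on $\mc{M}$, we lift $(\pi_-,\pi_+)$ to a smooth equivariant map $F:\widetilde{\mc{M}}\to T^1\Hyp^{n+1}$. Write $F(\varphi_t(v))=\psi_{\theta(v,t)}F(v)$. The map $F$ is a quasi-isometry, and the lifted orbits are uniform quasi-geodesics. Hence the functions $\theta(v,\cdot)$ are uniform quasi-isometries of $\R$ which fix both ends, and there is $T>0$ with $\theta(v,T)>0$ for all $v$. Replace $F(v)$ by $\psi_{a(v)}F(v)$, where $a(v)=T^{-1}\int_0^T\theta(v,t)\,dt$. The new map has speed $\theta(v,T)/T>0$ along the orbits. It is therefore an equivariant diffeomorphism, and it descends to the required orbit equivalence.
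\end{proof}

\end{document}
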